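# Ground state energy of the dilute spin-polarized Fermi gas: $p$-wave resonance and chiral pairing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the ground state energy density of the dilute spin-polarized Fermi gas near a $p$-wave resonance, up to an error $o(\rho^2)$, for stable interactions of fixed finite range. Close to the resonance the Fermi sea coexists with a condensate of molecules. The energy then contains a BCS term of order $\rho^2\log\rho$, and the next order selects the chiral $p_x+ip_y$ state unless the fraction of molecules is too large. We also derive the BCS momentum distribution.

## 1. Introduction and Main Results

The low-density asymptotics of the ground state energy is known for many quantum gases with repulsive interactions. We refer to [Dys57, LY98, YY09, FS20] for bosons, and to [LSS05, FGHP21, GHNS24, GHNS25] for fermions with spin, where the Huang–Yang formula is now a theorem. For spin-polarized fermions, Lauritsen and Seiringer [LS24a, LS24b] proved that the energy density is
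$$e(\rho)=\rho k_F^2\Big[\frac35+\frac2{5\pi}a^3k_F^3+o(a^3k_F^3)\Big],\qquad k_F=(6\pi^2\rho)^{1/3},\tag{1.1}$$
with $a^3$ the $p$-wave scattering volume.

These fermionic expansions describe a perturbed Fermi sea, and pairing is invisible in them. The BCS energy has been derived for reduced Hamiltonians, in which only pairs of zero total momentum interact; see [HP26] and its references. The passage from the BCS functional to a gas of molecules is studied in [HS12].

Much of the physical interest in the spin-polarized gas concerns the resonant regime, where $a^3$ diverges. Gurarie, Radzihovsky and Andreev [GRA05, GR07] and Cheng and Yip [CY05] predicted, by mean-field theory, that part of the Fermi sea then turns into molecules, which pair the remaining fermions in the chiral state of Anderson and Morel [AM61]. In this paper we derive this picture in the thermodynamic limit from the Schrödinger operator
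$$H_N^\lambda=\sum_j-\Delta_{x_j}+(1-\lambda)\sum_{i<j}V(x_i-x_j)+\sum_{i<j<l}W(x_i,x_j,x_l)$$
on antisymmetric functions in three dimensions. The potentials $V$ and $W$ are fixed, and $\lambda>0$ measures the distance to the resonance. We also find the corrections to mean-field theory, which enter at the order that decides the pairing symmetry.

### 1.1. Precise statement of results

Let $V$ be real, smooth, radial and supported in the unit ball. Let $W$ be real, smooth, symmetric, Euclidean invariant and of finite range.

**Definition 1.1.** $V$ is *resonant* if $-2\Delta+V$ is non-negative on odd functions and has zero as an eigenvalue there. The eigenfunctions are then the components of a real field $\phi(x)=x\,f(|x|)$. We normalize $\int\phi_i\phi_j=2\delta_{ij}$ and define $\gamma>0$ and the *detuning* $\nu$ by
$$\phi(x)=\frac{\gamma}{8\pi}\frac{x}{|x|^3}\quad(|x|\ge1),\qquad \nu=\lambda\int|\nabla\phi_1|^2 .$$

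Every radial potential with a negative part has a resonant multiple. As $\lambda\to0$, the scattering volume behaves as $a^3\sim-\gamma^2/(16\pi\nu)$.

**Definition 1.2.** The interaction is *stable* if for every $D$ there is a $c_D>0$ such that, on $\mathbb R^{3N}$ and for all $N$,
$$H_N^0\ge c_D\,\#\{i<j<l:\operatorname{diam}(x_i,x_j,x_l)\le D\}.$$

This is a strict form of the absence of bound clusters, which would otherwise dominate the energy at low density.

**Proposition 1.3.** *For every resonant $V$ there are $w_0,D_0$ such that the interaction is stable whenever $W\ge w_0\mathbb 1(\operatorname{diam}\le D_0)$.*

From now on $V$ is resonant and the interaction is stable. For $z\in\mathbb C^3$ write $\phi_{ij}=z\cdot\phi(x_i-x_j)$ and
$$\Phi_3^0[z]=\phi_{12}+\phi_{23}+\phi_{31},\qquad \Phi_4^0[z]=\phi_{12}\phi_{34}-\phi_{13}\phi_{24}+\phi_{14}\phi_{23}.$$
These describe a molecule and an atom, respectively two molecules, at rest. Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and supported in $[0,2]$. Put $\phi^R=\phi\,\chi(|\cdot|/R)$ and
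$$J_3^R[z]=V_{12}\phi^R_{23}+\tfrac12W_{123}\phi_{12},\qquad J_4^R[z]=\tfrac12\big(V_{12}\phi_{14}^R\phi_{23}^R+W_{123}\phi_{12}\phi^R_{34}\big).$$
The molecular density is $n=|z|^2$, and the angular momentum per molecule is $\ell=|\bar z\times z|/|z|^2\in[0,1]$.

**Proposition 1.4.** *For $j=3,4$ there is a unique antisymmetric, translation invariant solution $\Phi_j[z]$ of $H_j^0\Phi=0$ with*
$$\int_{B(0,R)^j}|\Phi-\Phi_j^0[z]|^2=O(R^5).\tag{1.2}$$
*There are real constants $g,u_0,u_1$, with $u_0>0$ and $u_0+u_1>0$, such that (integrating at $x_1=0$)*
$$\lim_{R\to\infty}\operatorname{Re}\int\overline{J_3^R}\,\Phi_3=gn,\qquad \lim_{R\to\infty}\operatorname{Re}\int\overline{J_4^R}\,\Phi_4=(u_0+u_1\ell^2)n^2=:U(z).$$

For $k>0$ let $\rho_F=k^3/(6\pi^2)$ and
$$F(n,\ell)=\frac{\gamma^2\rho_F}{8}\,n\Big[\log\frac{\gamma^2n}{64k^2}+\frac{11}3+\log(1+\ell)-\ell\Big]+g\rho_Fn+(u_0+u_1\ell^2)n^2.\tag{1.3}$$
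Define also
$$I(y)=3\int_0^1\frac{s^4(1-s)^2(2+s)}{y-s^2}\,ds\quad(y\ge1),\qquad I(1)=6\log2-4 .$$

We work on the torus $\Lambda$ of side $L$. All statements hold for $L$ large enough depending on the density, so the thermodynamic limit is taken first. Let $e(\rho)$ be the least energy per volume among states of mean density $\rho$.

**Theorem 1.5.** *Fix $y>0$ and let $\nu=2yk_F^2$. As $\rho\to0$ we have, for $y\ge1$,*
$$e(\rho)=\tfrac35k_F^2\rho-I(y)\gamma^2\rho^2+o(\rho^2).$$
*For $y<1$ we have, with $k^2=\nu/2$ and $n=(\rho-\rho_F)/2$,*
$$e(\rho)=\tfrac35k^2\rho_F+\nu n+\min_{0\le\ell\le1}F(n,\ell)-I(1)\gamma^2\rho_F^2+o(\rho^2).$$

**Remark 1.6 (Chirality).** We have $\partial_\ell F=n\ell\,[2u_1n-\gamma^2\rho_F/(8+8\ell)]$, so the minimizing $\ell$ is unique. It equals $1$, meaning $z\propto(1,i,0)$ up to a rotation, exactly when $32u_1n\le\gamma^2\rho_F$. For every stable interaction this holds on an interval $y_0<y<1$. The minimizer is $0$ when $16u_1n\ge\gamma^2\rho_F$, and in between $1+\ell=\gamma^2\rho_F/(16u_1n)$.

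**Remark 1.7.** The first term of (1.3) agrees with [GRA05, Eq. (7)]. Since $I(y)\sim3/(40y)$, the first formula of Theorem 1.5 takes the form (1.1) for large $y$.

**Remark 1.8.** We do not know whether a resonant radial $V$ can be stable with $W=0$. Bound trimers are expected near strong resonances [LCG07, JPC08], and $W$ serves to remove them.

### 1.2. Second quantization

Let $H^\lambda$ be the Hamiltonian on Fock space and $a(f)=\int\bar f(x)a_x\,dx$. Fix a smooth radial $\varrho$ with $\int\varrho=1$, and a smooth field $l(x)=x\,l_0(|x|)$ with $\int l_i\phi_j=\delta_{ij}$, both real and supported in $B(0,1/2)$. The *molecule field* is the bounded operator
$$A_x=\iint\varrho\big(\tfrac{x_1+x_2}2-x\big)\,l(x_1-x_2)\,a_{x_2}a_{x_1}\,dx_1dx_2 .$$
For a Hermitian $3\times3$ matrix $M$, which splits the resonance, put
$$K=H^\lambda-\mu\,d\Gamma(1)+\int A_x^*\cdot MA_x\,dx,\qquad\mu=k^2,\qquad \xi_p=p^2-\mu .$$

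**Notation.** Expectations $\langle\cdot\rangle$ of extensive operators and ground state energies $E(\cdot)$ are per unit volume, and $\operatorname{av}$ denotes an average. For families of operators and a given state $\Psi$ we write
$$(O,O')=\operatorname{av}_x\langle O_x\Psi,O'_x\Psi\rangle,\qquad\|O\|^2=(O,O),\qquad\|O_{xy}\|_D^2=\operatorname{av}_x\int_{|x-y|\le D}\|O_{xy}\Psi\|^2dy,$$
summed over components. Functions are regarded as families of multiples of the identity. We put $\mathsf L=\log(1/k)$, and $\lessapprox$ means $\lesssim$ up to a power of $\mathsf L$.

**Theorem 1.9.** *Let $k\to0$ with $|M|\le Ck^3$ and $\frac18\gamma^2\rho_F\mathsf L-Ck^3\le\nu-2\mu\le Ck^2$. Then*
$$E(K)=-\frac{k^5}{15\pi^2}-I\Big(\frac\nu{2\mu}\Big)\gamma^2\rho_F^2+\min_{z\in\mathbb C^3}\mathcal F(z)+o(k^6),$$
*where $\mathcal F(z)=(\nu-2\mu)n+\bar z\cdot Mz+F(n,\ell)$.*

**Theorem 1.10.** *Suppose in addition that $k^{-6}\mathcal F(k^{3/2}\,\cdot)$ converges to a function whose minimizer $w$ is unique up to a phase. Let $\Psi$ be any state with $\langle K\rangle\le E(K)+o(k^6)$.*

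*(i) For every $b<3/2$ we have $k^{-3}(A_{x,i},A_{x+y,j})\to\bar w_iw_j$, uniformly for $|y|\le k^{-b}$.*

*(ii) For real $\varphi\in C_c^\infty(\mathbb R\times S^2)$ put $\mathbb S=k^{5/2}\sum_p\varphi(k^{-5/2}\xi_p,p/|p|)\,a_p^*a_p$. Then*
$$k^{-6}\langle\mathbb S\rangle\to\frac1{2(2\pi)^3}\int_{\mathbb R}\int_{S^2}\varphi(x,\theta)\,\frac12\Big(1-\frac{x}{\sqrt{x^2+\gamma^2|\theta\cdot w|^2}}\Big)\,d\theta\,dx .$$

Thus the momentum distribution is that of BCS theory, with gap function $\gamma k^{5/2}|\theta\cdot w|$. Inside the chiral range, an arbitrarily small fixed $h>0$ in $\bar z\cdot Mz=ihk^3(\bar z\times z)_3$ gives $w\propto(1,i,0)$. The gap function then vanishes at exactly two points. We do not claim order at infinite distance, nor a statement about the excitation spectrum.

### 1.3. Heuristics

The zero-energy state $\phi$ is square integrable, so it is a genuine molecule, of energy $\nu$. Molecules appear when $2\mu$ reaches $\nu$. A condensate $z$ couples to the Fermi sea through $\widehat{V\phi}(p)\approx i\gamma p$. For $|z|^2\sim k^3$ this gives a gap of order $k^{5/2}$, a coherence length $k^{-3/2}$ and an energy $k^6\log k$.

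Four further effects contribute at order $k^6$: atom–molecule collisions, molecule–molecule collisions, virtual conversion of two atoms into a molecule, and variations of $z$ over a coherence length. We pin $A$ to a classical field and raise this field from zero. The derivative of the energy follows from the identity $\langle[O,K]\rangle=0$, valid in any eigenstate. A one-dimensional inequality then shows that variations of $z$ gain nothing.

## 2. Rigorous Analysis

We write $X=(x+y)/2$ and $r=x-y$, with dual momenta $q$ and $p$. We put $f_x=f(x-\cdot)$ for a function and $f_x=f(x,\cdot)$ for a kernel. For antisymmetric $f$ let $O(f)=\frac12\iint\bar f(x,y)\,a_ya_x$. Then
$$[O(f),a_x^*]=a(f_x),\qquad[O(f),O(f')^*]=\tfrac12\iint\bar ff'-\int a^*(f'_x)a(f_x)\,dx.\tag{2.1}$$
We constantly use $\|a(f)\|_{\rm op}=\|f\|_2$.

Let $\vartheta(p)\in[0,1]$ be a smooth radial function of $p/k$, equal to $1$ for $|p|\le3k$ and to $0$ for $|p|\ge4k$. Define $v$, the low-momentum pair field $\Pi$, and $\mathbb B$ by
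$$\hat v=\vartheta\,\widehat{V\phi},\qquad\int\bar\zeta\cdot\Pi=O\big((\vartheta(-i\nabla)\zeta)(X)\cdot v(r)\big),\qquad\mathbb B(\zeta)=\int\bar\zeta\cdot\Pi+{\rm h.c.}$$

For the proof of Theorem 1.10 we allow $K$ to contain an extra term $s\mathbb S$, with $|s|\le1$. Its norm per volume is $O(|s|k^6)$. Let
$$E_{\rm BCS}(\zeta)=E\big(d\Gamma(\xi)+s\mathbb S+\mathbb B(\zeta)\big),\qquad E_F=E(d\Gamma(\xi)).$$
Then $E_F\to-k^5/(15\pi^2)$ as $L\to\infty$. Put $\Omega_0=\nu-2\mu+M\ge0$ and $\Omega=-\frac12\Delta+\Omega_0$. Fix a sufficiently small $\beta>0$ and let $q_0=k^{3/2-\beta}$.

**Definition 2.1.** A function $\zeta:\Lambda\to\mathbb C^3$ and a number $m$ are *admissible* if $\hat\zeta$ is supported in $|q|\le q_0$ and
$$\|\nabla\zeta\|^2+\operatorname{av}|\zeta|^4\lesssim k^6,\qquad\|\zeta\|_\infty^2=o(m),\qquad k^3\mathsf L^{30}\le m\lessapprox k^3 .$$

For $0\le t\le1$ let $A'=A-t\zeta$ and $E_t=E(K_t)$, where
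$$K_t=K+(1-t)\mathbb B(\zeta)+m\int A'^*\!\cdot A'-t\int(\overline{\Omega\zeta}\cdot A'+{\rm h.c.})-t^2\int\bar\zeta\cdot\Omega\zeta .$$
With $z=\zeta+m^{-1}\Omega\zeta$, completing the square gives
$$K_1+\int\bar\zeta\cdot\Omega\zeta+m^{-1}\int|\Omega\zeta|^2=K+m\int(A-z)^*\cdot(A-z).\tag{2.2}$$

**Proposition 2.2.** *There are admissible $\zeta,m$ with $E(K)\ge E_1+(\zeta,\Omega\zeta)-o(k^6)$.*

**Proposition 2.3.** *For admissible $\zeta,m$ we have $E_0=E_{\rm BCS}(\zeta)-I(\nu/2\mu)\gamma^2\rho_F^2+o(k^6)$.*

**Proposition 2.4.** *For admissible $\zeta,m$ we have $E_1=E_0+(\varpi+g\rho_F)\|\zeta\|^2+\operatorname{av}U(\zeta)+o(k^6)$, where*
$$\varpi=-\frac{\gamma^2}{12}\int p^2\Big[\frac{1-\vartheta^2}{\xi_p}-\frac1{p^2}-\frac\mu{p^4}\Big]\frac{dp}{(2\pi)^3}.$$

**Proposition 2.5.** *Let $s=0$, let $\hat\zeta$ be supported in $|q|\le q_0$, and let $\|\zeta\|_\infty\lessapprox k^{3/2}$. Then*
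$$E_{\rm BCS}(\zeta)\ge E_F+\operatorname{av}F_0(\zeta)-o(k^6),\qquad F_0(z)=\frac12\int\Big(|\xi_p|-\sqrt{\xi_p^2+|z\cdot\hat v(p)|^2}\Big)\frac{dp}{(2\pi)^3}.$$
*For constant $\zeta$ there is equality up to $o(k^6)$.*

*Proof of Theorem 1.9.* We first compute $F_0(z)+\varpi|z|^2$ for $|z|\lessapprox k^{3/2}$. Let $\Delta_\theta=\gamma k|\theta\cdot z|$ and $|p|=kx$, and split the radial integral at $|x-1|=\delta=k^{1/4}$. Outside this shell we expand the square root. Inside it we use $\xi$ as the variable. Up to errors which are smaller by a power of $k$,
$$\int_{x>0,\,|x-1|>\delta}\Big[\frac{x^4}{|x^2-1|}-x^2-1\Big]dx=\log\frac2\delta-\frac83,$$
$$\int_{|\xi|<2k^2\delta}\big(\sqrt{\xi^2+\Delta^2}-|\xi|\big)d\xi=\Delta^2\Big(\frac12+\log\frac{4k^2\delta}{\Delta}\Big).$$
Hence
$$F_0(z)+\varpi|z|^2=\frac k{8\pi^2}\operatorname{av}_\theta\Delta_\theta^2\Big(\log\frac{\Delta_\theta}{8k^2}+\frac{13}6\Big)+o(k^6).\tag{2.3}$$
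In suitable polar coordinates, $|\theta\cdot z|^2/n=\frac12\sin^2\!\theta_1\,(1+\sqrt{1-\ell^2}\cos2\theta_2)=:Q$. One has $\operatorname{av}Q=\frac13$ and $3\operatorname{av}Q\log Q=-\frac23+\log(1+\ell)-\ell$. So (2.3) is the first term of (1.3).

Propositions 2.2–2.5 now give
$$E(K)\ge E_F-I\gamma^2\rho_F^2+\tfrac12\|\nabla\zeta\|^2+\operatorname{av}\mathcal F(\zeta)-o(k^6),\tag{2.4}$$
which implies the lower bound.

For the upper bound use (2.2) with constant $\zeta$ and $m=k^3\mathsf L^{30}$. If $\nu-2\mu\le k^3\mathsf L^2$, let $\zeta$ minimize $\mathcal F$. Then $|\zeta|^2\lesssim k^3$, since $U(z)\gtrsim|z|^4$, and $m^{-1}|\Omega\zeta|^2=o(k^6)$. Otherwise $\min\mathcal F=o(k^6)$, and we take $\zeta=0$. ∎

*Proof of Theorem 1.5.* With $M=0$, $e(\rho)$ is the maximum of the concave function $\mu\mapsto E(K)+\mu\rho$. Let $F_*=\min_\ell F$. It is $C^1$ in $n>0$, because the minimizer is unique. Inserting the three cases of Remark 1.6 shows that it is strictly convex.

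Let $y<1$ and $\nu-2\mu=-F_*'(n)+xk^3$, with $|x|\le1$. By Theorem 1.9,
$$E(K)+\mu\rho=\tfrac35k^2\rho_F+\nu n-I(1)\gamma^2\rho_F^2+\min_{n'}\big[F_*(n')+(\nu-2\mu)(n'-n)\big]+o(k^6).$$
The minimum is largest at $x=0$, where it equals $F_*(n)$. It is smaller by at least $ck^6$ at $x=\pm1$. Concavity gives the claim.

Let $y\ge1$. Apply Theorem 1.9 between $\mu=k_F^2/2$ and the point where $\nu-2\mu=\frac18\gamma^2\rho_F\mathsf L$. Up to $o(k_F^6)$, the claimed value is not exceeded on this interval, and it is attained at $\mu=k_F^2-k_F^3\log^2k_F$. At both endpoints the function is smaller by at least $ck_F^6$. Concavity again gives the claim. ∎

**Structure of the paper.** Section 3 contains the a priori bounds. In Section 4 we compute $dE_t/dt$, and in Section 5 we analyse its three- and four-body terms. Section 6 proves Propositions 1.4 and 2.2–2.4 and Theorem 1.10. The appendices prove Propositions 1.3, 3.2 and 2.5.

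## 3. A Priori Bounds

### 3.1. A priori analysis of the interaction

Let $\mathcal N$ be the particle density, and $\mathcal N_3(D)$ the density of triples of diameter at most $D$. Define
$$\tilde a_x=a_x-a^*(\phi_x)\cdot A_x,\qquad G_{xy}=a_ya_x-\phi(x-y)\cdot A_x,$$
$$\mathcal P=\|\nabla\tilde a\|^2+\|\nabla A\|^2+\|a(\nabla\phi_x)A_x\|^2+\mathcal N_3(4).$$
On the torus we replace $\phi$ here by $\phi^{1/\kappa}$, where $\kappa/k\ge10$ is a constant fixed in Lemma 3.3. On $\mathbb R^3$ we omit the division by the volume. Let $\mathbb 1_{x,R}$ project onto configurations with a particle in $B(x,R)$.

**Lemma 3.1.** *For $R\ge1$ and $1\le D\ll1/\kappa$ (any $D\ge1$ on $\mathbb R^3$),*
$$\|\mathbb 1_{x,R}A_x\|^2\lesssim R^3\mathcal P,\tag{3.1}$$
$$\mathcal N_3(D)+\|G\|_D^2\lesssim D^C\mathcal P.\tag{3.2}$$
*If $n_Q$ is the average of $\|A_x\Psi\|^2$ over a cube $Q$ of side $1/k$, then*
$$\|A\|^4\le\operatorname{av}_Qn_Q^2\lesssim\mathcal P+k^6.\tag{3.3}$$

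*Proof.* For a unit ball $B$ in a cube $Q$ of side $CR$, Sobolev's inequality gives the Dyson-type bound
$$\int_Q|f|^2\lesssim R^3\Big(\int_Q|\nabla f|^2+\int_B|f|^2\Big).$$
Apply it to $x\mapsto(A_x\Psi)(Z)$ for each configuration $Z$, with $B$ centred at a point of $Z$. This proves (3.1) cube by cube, using only $\|\nabla A\|^2+\mathcal N_3(4)$.

Close pairs with no third particle within distance $R$ have density at most $CR^{-3}$. Hence $n_Q\lesssim R^{-3}+R^3\mathcal P_Q$ for $4\le R\le1/k$, where $\mathcal P_Q$ is the local density of $\mathcal P$. Also $n_Q\lesssim1$. Optimizing in $R$ gives (3.3).

For (3.2), cover space by overlapping cubes $Q$ of side $CD$, with particle numbers $N_Q$. If $N_Q\ge C'D^3$, then $N_Q^3$ is at most $CD^6$ times the number of triples of diameter at most $4$ in $Q$. It therefore suffices to bound the probability that $N_Q\ge3$. At most one fermion occupies the constant function on $Q$. By Poincaré's inequality, the probability is thus at most
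$$CD^2\int_Q\|\mathbb 1(N_Q\ge2)\nabla a_x\Psi\|^2dx.$$
Insert $a=\tilde a+a^*(\phi)A$. Since $a^*$ adds only one particle, we may insert $\mathbb 1(N_Q\ge1)$ in front of $A$ and use (3.1). This bounds $\mathcal N_3(D)$.

Next, $a_y\tilde a_x=G_{xy}+a^*(\phi_x)a_yA_x$. The last term, its $x$-gradient, and $\mathbb 1(N_Q\ge1)G$ are controlled by $\mathcal N_3(CD)$. Moreover, $\int_Qa_y^*\mathbb 1(N_Q=0)a_y\,dy\le1$. So $\mathbb 1(N_Q=0)\nabla_xG$ obeys the claimed bound. So does $G_{xy}+G_{yx}=\phi(x-y)(A_y-A_x)$. Up to such errors $G$ is both independent of $x$ and antisymmetric, and hence zero. ∎

The next bound is proved in Appendix A.

**Proposition 3.2.** *On $\mathbb R^3$ we have $\langle H^0\rangle\ge c\mathcal P$. On the torus, $\langle H^0\rangle\ge c\mathcal P-C\kappa^3\|A\|^2-C_\kappa L^{-1}\mathcal N$.*

### 3.2. Separating the Fermi sea

In the spirit of [FGHP21, LS24b], write $a_x=b_x+c_x$, where $c_x$ contains the momenta $|p|\le\kappa$. Then $\|\nabla^jc_x\|_{\rm op}\lesssim k^{3/2+j}$. We regard the $b$-particles as a separate species whose low modes are empty. Section 3.1 applies to this species and defines $A^b,\tilde b,\mathcal P_b,\mathcal N_b$. Let $K_b$ be its operator $H^\lambda-\mu\,d\Gamma(1)$, and put
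$$\mathcal E=\mathcal P_b+k^3\mathcal N_b+k^6,\qquad\mathbb H_0=\Big\langle\sum_{|p|\le\kappa}\xi_pa_p^*a_p\Big\rangle-E_F.$$
Let $\mathcal N_>$ be the density of $c$-particles with $|p|>3k/2$. Let $\mathcal N_{\rm ex}$ be the density of holes in the Fermi ball plus that of $c$-particles outside it. Splitting at $|\xi_p|=k^{5/2}$ gives
$$\mathcal N_{\rm ex}\lesssim k^{-5/2}(\mathbb H_0+k^6).\tag{3.4}$$

**Lemma 3.3.** *If $\kappa/k$ is large enough, then*
$$\langle K_b\rangle\ge c\mathcal P_b+(\nu-2\mu-Ck^3)\|A^b\|^2,\qquad\mathcal N_b\lesssim\|A^b\|^2+k^{-2}\mathcal P_b,\tag{3.5}$$
$$\|A-A^b\|^2+\|\nabla A\|^2+\|\nabla(\tilde a-c)\|^2+k^2\|\tilde a-c\|^2+k^2\|\tilde b\|^2\lesssim\mathcal E,\tag{3.6}$$
$$\langle H^\lambda\rangle-\mu\mathcal N=\langle K_b\rangle+E_F+\mathbb H_0+2\operatorname{Re}(A,\Pi)+O\big(k^{3/2}\mathcal N_b^{1/2}(\mathcal E+k^2\mathcal N_>)^{1/2}+k\mathcal E\big).\tag{3.7}$$
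*Moreover, Lemma 3.1 holds for the field $a$ with $\mathcal E$ in place of $\mathcal P$.*

*Proof.* Let $Y_x=b^*(\phi_x)\cdot A_x^b$. Splitting $\phi^{1/\kappa}$ into dyadic shells and using (3.1) gives $\|b(\phi_x)A_x^b\|\lesssim\kappa^{-1}\mathcal P_b^{1/2}$. Normal ordering then yields $\|Y\|^2\le2\|A^b\|^2+C\kappa^{-2}\mathcal P_b$.

We have $\phi^{1/\kappa}=\nabla\psi$ with $\|\psi\|_2\lesssim\kappa^{-1/2}$. Hence $Y=\operatorname{div}(b^*(\psi_x)A_x^b)-b^*(\psi_x)\operatorname{div}A^b_x$. Let $P$ project, in the variable $x$, onto momenta above $\kappa$. Then $b\Psi=P\tilde b\Psi+PY\Psi$ and $\|P\tilde b\|^2\le\kappa^{-2}\mathcal P_b$. Integrating the cross term by parts, we find
$$\mathcal N_b\le(2+C\kappa)\|A^b\|^2+C\kappa^{-2}\mathcal P_b .$$
By (3.2), the term $-\lambda V$ contributes $\nu\|A^b\|^2+O(k^2\mathcal P_b^{1/2}\|A^b\|+k^2\mathcal P_b)$. Proposition 3.2 gives (3.5) once $\mu/\kappa^2$ is small.

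The part of $\phi^{1/\kappa}$ with $|p|\le2\kappa$ has norm $O(k^{1/2})$, and its gradient has norm $O(k^{3/2})$. In $(1-P)\tilde b\Psi=-(1-P)Y\Psi$, the remaining part of $\phi$ only meets momenta of $A^b$ above $\kappa$. This bounds $\|\tilde b\|$.

Expanding $a=b+c$ gives $\|a_ya_x-b_yb_x\|_D^2\lesssim D^C(k^3\mathcal N_b+k^8)$ and $\mathcal N_3(D)\lesssim D^C\mathcal E$. Together with the preceding bounds on $\phi$, this proves (3.6) and the last assertion.

For (3.7) write
$$a_ya_x=b_yb_x+\mathsf m_{xy}+c_yc_x,\qquad \mathsf m_{xy}=(b_y-b_x)c_x+b_x(c_x-c_y).$$
We have $\|b_yb_x\|_1^2+k^{-3}\|\mathsf m\|_1^2\lesssim\mathcal N_b+\mathcal P_b$ and $\|c_yc_x\|_1\lesssim k^4$. The terms of $V$ without a factor $b_yb_x$ or its adjoint therefore fit into the error. So do the terms of $W$ containing a $c$, which are $O(\mathcal E^{1/2}(k^3\mathcal N_b+k^3\mathcal P_b+k^9)^{1/2})$.

In the cross term of $b_yb_x$ and $\mathsf m$, substitute $b=\tilde b+Y$ in $\mathsf m$ and move $b^*$ to the other side. With $x'$ on the segment from $x$ to $y$, we obtain the bound
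$$\|b_yb_x\|_1\big(k^{3/2}\mathcal P_b^{1/2}+k^{5/2}\|\tilde b\|\big)+\|A^b\|\big(k^{3/2}\|b(\nabla\phi_{x'})b_yb_x\|_1+k^{5/2}\|b(\phi_x)b_yb_x\|_1\big).$$
Both brackets are $O(k^{3/2}\mathcal E^{1/2})$, by (3.2) and the bounds above.

Finally, by (3.2), the cross term of $b_yb_x$ and $c_yc_x$ equals $2\operatorname{Re}(A,\Pi^c)+O(k^4\mathcal E^{1/2})$, where $\Pi^c_X=\frac12\int V\phi\,c_yc_x\,dr$. Every term of $\Pi^c-\Pi$ annihilates a momentum above $3k/2$. Hence $\|\Pi^c-\Pi\|\lesssim k^{5/2}\mathcal N_>^{1/2}$. ∎

### 3.3. The coupling to the Fermi sea

For fixed $0<\delta\le2$, let $\Pi^\delta$ be the part of $\Pi$ with both momenta in the Fermi ball, multiplied by $1-\chi(|q|/\delta k)$. Note that $\Pi^2=0$.

**Lemma 3.4.** *For every family $B_x$ and $0<\epsilon\le1$,*
$$|(B,\Pi-\Pi^\delta)|\lesssim\delta^{1/2}k^3\|\nabla B\|+\mathsf L^2(\mathbb H_0+k^6)^{1/2}\big(\epsilon^{-1}k^{3/2}\|B\|+\epsilon\|\nabla B\|\big).$$

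*Proof.* The operator $\Pi_x$ is a superposition of products $c_{x+x'}c_{x+x''}$ of total weight $O(k)$. Decompose it dyadically into blocks $|q|\sim\tau k$, the lowest block being $|q|\lesssim k^{3/2}$, with $\tau=k^{1/2}$.

Consider a term which annihilates an excitation, and split that factor into dyadic shells $|\xi|\sim\tau'k^2$, $\tau'>\tau$, and the inner shell $|\xi|\le\tau k^2$. By momentum conservation the other factor lies in a shell of comparable thickness. Its operator norm is therefore $O((\tau'k^3)^{1/2})$. The norm of the term is at most
$$C\big(k^{3/2}\mathsf L\,\mathbb H_0^{1/2}+k^{5/2}\tau^{1/2}\mathcal N_{\rm ex}^{1/2}\big).$$

The remaining term has both momenta in the Fermi ball. Its adjoint annihilates holes and obeys the same bound. By (2.1), the norm of the term exceeds that of its adjoint by at most $Ck^4\tau^{3/2}$, and it occurs only for $\tau\lesssim\delta$.

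The blocks of $B$ have norm at most $\|B\|$ and, except for the lowest, at most $C\|\nabla B\|/(\tau k)$. Sum over $\tau$ and use (3.4). ∎

**Lemma 3.5.** *For $m\ge k^3\mathsf L^{30}$, any smooth $\zeta$ and any fixed $\delta>0$,*
$$\begin{aligned}\langle K+(1-t)\mathbb B(\zeta)\rangle\ge{}&E_{\rm BCS}(\zeta)+c\big(\mathcal E+k^2\mathcal N_>+\mathsf L^{-9}\mathbb H_0\big)+(A,\Omega_0A)\\&-\tfrac m2\|A'\|^2-\delta\|\nabla\zeta\|^2-C_\delta(k^3\|\zeta\|^2+k^6),\end{aligned}$$
*with $c$ independent of $\delta$.*

*Proof.* Let $K_c=\sum_{|p|\le\kappa}\xi_pa_p^*a_p+s\mathbb S+\mathbb B(\zeta)$. Up to the error in (3.7), the left side equals
$$\langle K_b+K_c\rangle+(A,MA)+2\operatorname{Re}(A',\Pi).$$
The difference $\langle K_c\rangle-E_{\rm BCS}(\zeta)$ is bounded below by each of
$$k^2\mathcal N_>-Ck^3\|\zeta\|^2,\qquad\tfrac12\mathbb H_0-C(k^3\mathsf L^8\|\zeta\|^2+\|\nabla\zeta\|^2+k^6).$$
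For the first bound, the terms of $\mathbb B$ with a momentum above $3k/2$ are $O(k^{5/2}\|\zeta\|\mathcal N_>^{1/2})$, and the restriction of $K_c$ to the other modes is at least $E_{\rm BCS}$. The second follows from Lemma 3.4 with $\epsilon=\mathsf L^{-2}$ and from $E_{\rm BCS}\le E_F+Ck^6$.

Combine the two bounds with weights $1-\mathsf L^{-9}$ and $\mathsf L^{-9}$. Estimate $(A',\Pi)$ by Lemma 3.4 with $\epsilon=\mathsf L^{-7}$, and use (3.5). Replacing $A^b$ by $A$ there costs $O(k^{1/2}\mathcal E)$. By (3.3), $k^3\|A\|^2\lesssim k^3\mathcal E^{1/2}$, so all errors can be absorbed. ∎

For admissible $\zeta,m$, call $\Psi$ an *approximate ground state* of $K_t$ if $\langle K_t\rangle\le E_{\rm BCS}(\zeta)+C_0k^6$ for a fixed $C_0$. In $K_t$ the terms with $\Omega_0$ combine to $(A',\Omega_0A')\ge0$. Lemma 3.5 therefore gives
$$\mathcal E+k^2\mathcal N_>+m\|A'\|^2\lesssim k^6,\quad\mathcal N\lesssim k^3,\quad\mathcal N_{\rm ex}\lessapprox k^{7/2},\quad\|\zeta\|_\infty\|A'\|=o(k^3).\tag{3.8}$$
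Let $d_x$ be $a_x$ with the momentum cutoff $\chi(|p|/k)$. By (3.6) and (3.8),
$$a_x=d_x+a^*(\phi^{1/\kappa}_x)\cdot A_x+\mathsf r_x,\qquad\|\mathsf r\|+k^{-1}\|\nabla\mathsf r\|\lessapprox k^{7/4}.\tag{3.9}$$

## 4. Calculation of Commutators

For $|\omega|\le2k^2$ define a molecular wave function adapted to the Fermi sea by
$$\hat\psi_\omega(p)=-\frac{(1-\vartheta(p))\widehat{V\phi}(p)}{2p^2-\omega}.$$
It is analytic in $\omega/k^2$ and satisfies $|\nabla^j\psi_\omega(r)|\lesssim\langle r\rangle^{-2-j}\langle kr\rangle^{-N}$ for all $j,N$. Since $\hat\phi=-\widehat{V\phi}/(2p^2)$, we have $\psi_\omega-\phi=O(k^2)$ in $C^1$ on bounded sets.

For $f=e^{iqX}z\cdot\psi_\omega(r)$, Equation (2.1) and normal ordering give
$$[O(f),H^\lambda-\mu\,d\Gamma(1)]=\big(\omega+\tfrac12q^2-2\mu\big)O(f)+O(e^{iqX}z\cdot v)+O(e^{iqX}z\cdot h_\omega)+\mathbb T(f).\tag{4.1}$$
Here $h_\omega=V((1-\lambda)\psi_\omega-\phi)=O(k^2)$ and
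$$\mathbb T(f)=(1-\lambda)\iint V(x-y)\,a_x^*a(f_y)a_ya_x+\frac12\iiint W\big[\bar f(x,y)a_{x'}^*+a_x^*a_y^*a(f_{x'})\big]a_{x'}a_ya_x .$$
The normalization of $\phi$ and the expansion $\widehat{V\phi}(p)=i\gamma p+O(|p|^3)$ yield
$$\frac12\int h_{\omega,i}\,\phi_j=\delta_{ij}\big(\nu-\omega+\varpi_1(\omega)+O(k^4)\big),\tag{4.2}$$
$$\varpi_1(\omega)=-\frac{\gamma^2}6\int p^2\Big[\frac{1-\vartheta}{2p^2-\omega}-\frac1{2p^2}-\frac\omega{4p^4}\Big]\frac{dp}{(2\pi)^3}=O(k^3).$$
Put $\varpi_1=\varpi_1(2\mu)$ and
$$\varpi_2=\varpi-\varpi_1=-\frac{\gamma^2}{12}\int\frac{p^2\vartheta(1-\vartheta)}{\xi_p}\frac{dp}{(2\pi)^3}.$$

For $\zeta=\sum_q\zeta_qe^{iqx}$ let $f^\zeta=\sum_qe^{iqX}\zeta_q\cdot\psi_{2\mu-q^2/2}(r)$. With this choice the first term of (4.1) vanishes.

**Lemma 4.1.** *If a ground state of $K_t$ is an approximate ground state, then in this state*
$$\langle\partial_tK_t\rangle=2\big(t\varpi_1+(1-t)\varpi_2\big)\|\zeta\|^2+2\operatorname{Re}\langle\mathbb T(f^\zeta)\rangle+o(k^6).$$

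*Proof.* Differentiation gives $\langle\partial_tK_t\rangle=-2\operatorname{Re}(\zeta,\Pi+(m+\Omega)A')$. We compute the terms of $\langle[O(f^\zeta),K_t]\rangle=0$.

By (4.1), (4.2) and (3.2), the operator $H^\lambda-\mu\,d\Gamma(1)$ contributes
$$(\zeta,\Pi)+(\zeta,(\Omega-M)A)+t\varpi_1\|\zeta\|^2+\langle\mathbb T(f^\zeta)\rangle+o(k^6).$$

For $(1-t)\mathbb B(\zeta)$ use (2.1). The scalar part is $(1-t)\varpi_2\|\zeta\|^2+o(k^6)$. The one-body part annihilates a momentum between $2k$ and $\kappa$. It is therefore $O(\|\zeta\|_\infty^2k^{3/2}\mathcal N_{\rm ex}^{1/2})=o(k^6)$.

The remaining terms are $\int[O(f^\zeta),A_x^*]\cdot B_x$, with $B=MA+mA'-t\Omega\zeta$ and $\|B\|\lesssim k^{7/2}$. The scalar part of this commutator is $\bar\zeta$, up to an error of norm $O(k^2\|\zeta\|)$. Its one-body part contributes $O(\|\zeta\|_\infty\mathcal N^{1/2}\|B\|)$. These terms thus give $(\zeta,B)+o(k^6)$. Adding the three contributions proves the lemma. ∎

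## 5. Bounding Error Terms

In this section $\Psi$ is as in Lemma 4.1. Let $\eta_X=\zeta_i(X)d_X$ if $j=3$, and $\eta_X=\zeta_i(X)\zeta_{i'}(X)$ if $j=4$. Then $\|\eta\|\lesssim k^3$. Define the *amplitudes*
$$\Phi(x_1,\dots,x_j)=k^{-6}\,(\eta_X,a_{X+x_j}\cdots a_{X+x_1}),$$
denoted by $\Phi^i$ and $\Phi^{ii'}$ respectively. Write $J_3^R[z]=\sum z_iJ^R_i$ and $J_4^R[z]=\sum z_iz_{i'}J^R_{ii'}$.

### 5.1. The tails of the molecules

**Lemma 5.1.** *If $|\nabla_x^jf(x,y)|\le\epsilon\langle r\rangle^{-2-j}\langle kr\rangle^{-10}$ for $j=0,1$, then $|\langle\mathbb T(f)\rangle|\lessapprox\epsilon k^{9/2}$. Moreover, for fixed large $R$,*
$$k^{-6}\langle\mathbb T(f^\zeta)\rangle=\sum_i\int J_i^R\,\Phi^i+2t\sum_{i,i'}\int J^R_{ii'}\,\Phi^{ii'}+O(R^{-1/3})+o(1),\tag{5.1}$$
*where $x_1$ is integrated against $\varrho(x_1)$.*

*Proof.* Splitting $f$ into dyadic shells, (3.1) and (3.2) give
$$\|a(f_y)a_ya_x\|_1\lesssim\epsilon k^2,\qquad\|a(f_y-f_x)a_ya_x\|_1\lessapprox\epsilon k^3 .$$
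By antisymmetry, for any family $B$,
$$\iint V B_x^*a(f_y)a_ya_x=\frac12\iint V\big[(B_x-B_y)^*a(f_y)+B_y^*\,a(f_y-f_x)\big]a_ya_x .$$
We insert the three terms of (3.9) for $B$. The term $d$ contributes $\lessapprox\epsilon k^{9/2}$, and $\mathsf r$ contributes $\lessapprox\epsilon k^{19/4}$. For $a^*(\phi)A$, the part containing $A_x-A_y$ is $O(\epsilon k^5)$.

The rest pairs $A_x\Psi$ with vectors $a(f')a(f'')a_ya_x\Psi$, where $f'$ decays like $|r|^{-2}$ and $f''$ like $|r|^{-3}$. Apply (3.1) to the smaller of two shells, of radii $R'$ and $R''$. The corresponding piece has norm at most
$$C\epsilon k^3R'^{-1/2}R''^{-3/2}\min(R',R'')^{3/2}.\tag{5.2}$$
This is summable, and the sum over $\max(R',R'')\ge R$ is $O(\epsilon k^3R^{-1/3})$.

In the terms with $W$, use (3.9) for $a_{x'}^*$ and (3.2) for $a_x^*a_y^*$. Cauchy–Schwarz with $\mathcal N_3\lesssim k^6$ bounds them by $C\epsilon k^{9/2}$. The parts with $\mathsf r$ or $G$ are smaller by a power of $k$, and tails beyond $R$ gain a factor $R^{-1/2}$. This proves the first claim.

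The kernel $f^\zeta-\zeta(x)\cdot\psi_{2\mu}(r)$ satisfies the hypothesis with $\epsilon\lessapprox k^{1/2}q_0$, so it is negligible. For the same reason $\zeta$ may be evaluated at any point of a bounded cluster. By (3.8), $\||\zeta|A\|\lesssim k^3$. Hence, by (5.2), we may replace $\psi_{2\mu}$ and $\phi^{1/\kappa}$ by $\phi^R$ at a cost $O(R^{-1/3}k^6)$, in all terms except the one containing both $V$ and $d$.

For that term put $\theta=\psi_{2\mu}-\phi^R$, so that $\|\theta\|_2+R\|\nabla\theta\|_2\lesssim R^{-1/2}$ and $|\hat\theta(p)|\lesssim|p|^{-1}$. Write $a_ya_x=\phi A+G$. The part with $G$ is $O(R^{-1/2}k^6)$. The other part is a sum of terms $(\zeta_id_x,a(h_x)A_{x,i'})$ with $|\hat h(p)|\lesssim|p||\hat\theta(p)|$.

For $|p|\le3k$ we have $\hat\theta=-\hat\phi^R=O(R^2k)$, which is negligible. A dyadic block $|p|\sim P\ge3k$ only meets momenta of $A$ above $cP$. It thus contributes at most
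$$Ck^3\|\nabla A\|\min(P^{1/2},R^{-3/2}P^{-1}).$$
The sum over $P$ is $O(R^{-1/2}k^6)$.

Finally, in the truncated terms replace the factor $A^*$ by $t\bar\zeta$. The error is $O(\|\zeta\|_\infty\|A'\|k^3)=o(k^6)$. Since $\|\nabla\eta\|\lesssim k^4$, we may average the position of $\eta$ with $\varrho$. This gives (5.1). ∎

### 5.2. The scattering equation

**Lemma 5.2.** *Along any sequence $k\to0$, with $t$ and $\zeta$ allowed to vary, a subsequence of $\Phi$ converges in distributions to a translation invariant solution of $H_j^0\Phi=0$. The limit satisfies (1.2) with $\Phi_j^0[z]$ replaced by*
$$\Phi^0=\lim k^{-6}\,t\rho_F\operatorname{av}\big(\bar\zeta_i\,\Phi_3^0[\zeta]\big),\quad\text{respectively}\quad\Phi^0=\lim k^{-6}\,t^2\operatorname{av}\big(\bar\zeta_i\bar\zeta_{i'}\,\Phi_4^0[\zeta]\big).$$

*Proof.* The amplitudes are bounded as distributions by (3.2). Their limits are translation invariant, since $\|\nabla\eta\|\lesssim k^4$. The functions defining $\Phi^0$ are bounded in a finite-dimensional space.

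*Step 1: the equation.* Let $B_X$ be the translate by $X$ of $a(f_j)\cdots a(f_1)$, with $f_i\in C_c^\infty$. Then $\|B\|\lesssim k^3$. We use $\langle[\int\eta_X^*B_X\,dX,K_t]\rangle=0$.

After normal ordering, the terms of $[B_X,H^0]$ without creation operators give $\Phi$ tested against $H_j^0(f_1\wedge\dots\wedge f_j)$. Each other term has at least three annihilation operators, and one or two creation operators near $X$. Move the latter onto $\eta_X\Psi$. This gains a factor $k^{3/2}$, up to logarithms. The commutator of $B$ with $K_t-H^0$ has norm $\lessapprox k^{7/2}$. This settles $j=4$.

For $j=3$ we must also show that $(\zeta_i[d,K_t],B)=o(k^6)$. The terms of $K_t$ other than $V$ and $W$ give commutators of norm $\lessapprox k^{7/2}$, which suffices.

The commutator with $V$ is a low-momentum part of $\int V(x-y)a_y^*a_ya_x\,dy$. Its norm is bounded by a constant times that of a smooth average of this expression over a ball of radius $S\ll1/k$. Use
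$$\Big\|\int a_y^*\Psi_y\,dy\Big\|^2\le\int\|\Psi_y\|^2dy+\iint\|a_{y'}\Psi_y\|^2dy\,dy',$$
where $y,y'$ range over the support of $y\mapsto\Psi_y$. With (3.2), the squared norm is $O(S^{-3}(k^3+S^Ck^6))$. Taking for $S$ a small power of $1/k$, the norm is $O(k^{3/2+c})$, which suffices.

The commutator with $W$ pairs $a_{x'}a_ya_x\Psi$ with $a_{x'}a_yB'_x\Psi$, where $B'$ is a smooth average of $\bar\zeta_iB$. Use $N(N-1)\le2+N(N-1)(N-2)$ for the particle number near $x$. Since $B'$ anticommutes with annihilation operators and $\|B'_x\|_{\rm op}\lesssim\|\zeta\|_\infty$, this term is $O(\|\zeta\|_\infty k^6)$.

*Step 2: square integrability.* Let $B$ be any family with $\|B\|\lesssim k^3$. Then
$$\text{every limit of }k^{-6}(\eta_X,a_{X+y_h}\cdots a_{X+y_1}B_{X+x})\text{ lies in }L_x^\infty L_y^2.\tag{5.3}$$
Indeed, $\|\mathbb 1_{X,D}\eta_X\|=o(k^3)$ for fixed $D$, so we may insert $1-\mathbb 1_{X,D}$. Then use Cauchy–Schwarz and
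$$\int_{B(X,D)^h}a_{y_1}^*\cdots a_{y_h}^*(1-\mathbb 1_{X,D})\,a_{y_h}\cdots a_{y_1}\,dy\le h!.$$

*Step 3: the scattered wave.* Let $\Theta(x;y)$ be the limit in (5.3) for $h=j-2$ and $B=A$. It exists, being a smeared version of $\Phi$. Write $\Theta=\Theta^0+\Theta'$ according to $A=t\zeta+A'$. By (3.8) and (3.2),
$$\Theta^0=\lim k^{-6}t\rho_F\operatorname{av}(\bar\zeta_i\zeta),\quad\text{respectively}\quad\Theta^0=\lim k^{-6}t^2\operatorname{av}\big(\bar\zeta_i\bar\zeta_{i'}\,\zeta\;\zeta\cdot\phi(y_1-y_2)\big).$$
By (5.3) and translation invariance, $\nabla_x\Theta'$ is square integrable at fixed $y_1$. We show that $\Theta'$ has no constant part at $x=\infty$.

Test in $y$ with a fixed function. This produces an operator $C_X$, which is a smeared annihilation operator or a pair operator. Average in $x$ with a mollifier of Fourier support $|q|\le1/S$. For $j=4$, (3.2) gives $C=C^0+C'$, where $C^0$ is a linear function of $t\zeta$ and $\|C'\|\lesssim\|A'\|+k^3$. The part $C^0$ contributes $o(1)$ by (3.8). For $j=3$ put $C'=C$.

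Split the mollified $A'$ into dyadic blocks $|q|\sim P\lesssim1/S$, the lowest being $|q|\le10k$. For each block we may replace $C'$ by its part $C'_P$ with momenta $O(P)$. By the anticommutation relations for $j=3$, and by (2.1) for $j=4$,
$$\|C_P'^*\eta\|\lesssim P^{3/2}k^3+\|\zeta\|_\infty^2(\|A'\|+k^3).$$
The lowest block of $A'$ has norm at most $\|A'\|$, and the others have norm $O(k^3/P)$. By (3.8), the average of $\Theta'$ is $O(S^{-1/2})$. (The tested amplitude grows at most linearly in $x$, uniformly in $k$, so the average commutes with the limit.)

Hardy's inequality in $x$ therefore applies, and gives $\int_{B(0,R)^{j-1}}|\Theta'|^2=O(R^5)$.

*Step 4: conclusion.* Apply (5.3) with $h=j-1$ and $B=\nabla(\tilde a-c)$. The term $\nabla c$ is $O(k^{-3}k^{5/2}k^{3/2})$ and drops out. So does the term in which $a^*(\phi^{1/\kappa}_x)$ is not contracted, because $\|a(\phi_x^{1/\kappa})\|^2\lesssim k^{-2}\mathcal N\lesssim k$. Thus
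$$\nabla_{x_1}\Big[\Phi-\sum_{h=2}^j(-1)^h\phi(x_1-x_h)\cdot\Theta(x_1;x_2,\dots,\widehat{x_h},\dots,x_j)\Big]$$
has squared norm $O(R^3)$ on $B(0,R)^j$.

The part of the sum with $\Theta^0$ equals $\Phi^0$, up to a function independent of $x_1$. The part with $\Theta'$ has squared norm $O(R^5)$. By Poincaré's inequality, $\Phi-\Phi^0$ lies within $O(R^{5/2})$ of a function independent of $x_1$. The projection onto such functions has norm at most $j^{-1/2}$ on antisymmetric functions. This proves (1.2). ∎

## 6. Finalizing the Proof

### 6.1. The energy without condensate

*Proof of Proposition 2.3.* Fix $0<\delta<1$. With $K_c$ as in the proof of Lemma 3.5, let
$$\widetilde K_t=K_b+K_c+m\int A^{b*}\!\cdot A^b+t\int(A^{b*}\!\cdot\Pi^\delta+{\rm h.c.}),$$
restricted to states whose low $b$-modes are empty. By (3.5), $E(\widetilde K_0)=E_{\rm BCS}(\zeta)$.

The proof of Lemma 3.5 applies to $\widetilde K_t$, uniformly in $\delta$. Use the ground state of $K_c$ without $b$-particles as a trial state. It follows that ground states of $K_0$ and of $\widetilde K_t$ satisfy (3.8) with $A'=A$. In particular $\mathcal N_b=o(k^3)$. Equation (3.7) and Lemma 3.4 then give
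$$E_0=E(\widetilde K_1)+O(\delta^{1/2}k^6)+o(k^6).$$

A pair of momenta occurring in $\Pi^\delta$ has $\nu-2p^2\ge q^2/2\ge\delta^2k^2/2$. Let $Z^{(h)}$ be $\Pi^\delta$ with its symbol multiplied by $(2p^2/k^2)^h/(\nu-2p^2)$. Extending these symbols smoothly shows that $\|Z^{(h)}_x\|_{\rm op}\lesssim_\delta10^hk^2$.

Define $\psi_\omega$ and $v$ as before, but with the cutoff $\vartheta(kp/\kappa)$. Expand $\psi_\omega=\sum_h(\omega/k^2)^h\psi^{(h)}$, whose terms decrease faster than $100^{-h}$, and put
$$O=\frac12\sum_{h\ge0}\iint Z_X^{(h)*}\cdot\psi^{(h)}(r)\,b_yb_x .$$
This operator fills two holes and removes a molecule with $\omega=2p^2$. The $Z^{(h)}$ commute with the $b$-field and equal their own averages at scale $1/k$. By Minkowski's inequality, they may be treated as functions of size $k^2$ in the estimates above.

We evaluate $\langle[O,\widetilde K_t]\rangle=0$. Consider first the four terms of (4.1).

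1. The first cancels the commutator with the kinetic energy of the two holes.
2. The second is $O(k^2k^{5/2}\mathcal N_b^{1/2})=o(k^6)$.
3. The third is $(\Pi^\delta,A^b)+o(k^6)$, by (4.2) and (3.2).
4. The fourth is $\lessapprox k^{13/2}$. This follows from the first part of the proof of Lemma 5.1, with $d=0$ and $\mathsf r=\tilde b$.

By (2.1), the commutators with $\mathbb B(\zeta)$, $s\mathbb S$ and the term with $m$ are $O((k^3\|\zeta\|+k^{9/2}+mk^2)\mathcal N_b^{1/2})=o(k^6)$. The last term of $\widetilde K_t$ gives $t(Z^{(0)},\Pi^\delta)+O(k^3\mathcal N_b+k^7)$.

Normal order $(Z^{(0)},\Pi^\delta)$ with respect to the Fermi sea. The non-constant terms are $O(k^{9/2}\mathcal N_{\rm ex}^{1/2})=o(k^6)$. Up to $O(\delta k^6)$, the constant is
$$\frac{\gamma^2}2\iint_{|p_1|,|p_2|\le k}\frac{p^2}{\nu-2p^2}\frac{dp_1dp_2}{(2\pi)^6}=I\Big(\frac{\nu}{2\mu}\Big)\gamma^2\rho_F^2 .$$
Here $p=(p_1-p_2)/2$, and $|p|/k$ has probability density $12x^2(1-x)^2(2+x)$.

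By the Hellmann–Feynman theorem, $\frac d{dt}E(\widetilde K_t)=-2tI\gamma^2\rho_F^2+O(\delta k^6)+o(k^6)$ for almost every $t$. Integrate and let $\delta\to0$. ∎

### 6.2. Switching on the condensate

*Proof of Propositions 1.4 and 2.4.* We begin with uniqueness. Let $\Phi$ be the difference of two solutions, viewed modulo translations. Its squared norm on a ball of radius $R$ is $O(R^2)$. For a symmetric cutoff $\chi_R$ at scale $R$,
$$\langle\chi_R\Phi,H_j^0\chi_R\Phi\rangle=\int|\nabla\chi_R|^2|\Phi|^2\le C.$$
By stability, every antisymmetric test function $f$ defines a bounded functional for the norm $\langle u,H_j^0u\rangle^{1/2}$. By the Riesz theorem there is a test function $f'$ such that $f-H_j^0f'$ has dual norm at most $\delta$. For large $R$,
$$|\langle f,\Phi\rangle|=|\langle f-H_j^0f',\chi_R\Phi\rangle|\le C\delta.$$
Hence $\Phi=0$.

The function $E_t$ is Lipschitz, and $E_t'=\langle\partial_tK_t\rangle$ almost everywhere. As long as $E_t\le E_{\rm BCS}+C_0k^6$, Lemmas 4.1 and 5.1 give $|E_t'|\lesssim k^6$. By Proposition 2.3 this condition holds on an interval $[0,t_0]$ independent of $k$.

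Apply Lemma 5.2 at $t=t_0$ with constant $\zeta=k^{3/2}z$. This proves the existence of $\Phi_j[z]$. The proof of Lemma 5.1 bounds the tails of the two sums in (5.1) separately, so the limits $R\to\infty$ exist.

By uniqueness, $\Phi_3[z]$ is linear in $z$ and $\Phi_4[z]$ is linear in $z\otimes z$. By rotation invariance, the first limit is a multiple of $|z|^2$. The second is a combination of $|z|^4$ and $|z\cdot z|^2=(1-\ell^2)|z|^4$.

For general $\zeta$, uniqueness identifies the limits in Lemma 5.2. Therefore, uniformly for almost all $t$ with $E_t\le E_{\rm BCS}+C_0k^6$,
$$E_t'=2\big(t\varpi_1+(1-t)\varpi_2+tg\rho_F\big)\|\zeta\|^2+4t^3\operatorname{av}U(\zeta)+o(k^6).$$
The main term is bounded by $Ck^6$ with $C$ independent of $C_0$. For large $C_0$, continuity shows that the condition holds on all of $[0,1]$. Integration gives Proposition 2.4.

It remains to show $U>0$. Take $\zeta=(Jk^3)^{1/2}z$, with $|z|=1$ and $J$ large and fixed. At $t=1$ we have $\|A\|^2=(J+o(1))k^3$. Lemma 3.5 and (3.3) give
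$$E_1-E_{\rm BCS}\ge(cJ^2-CJ)k^6,$$
with constants independent of $J$. The left side is $(J^2U(z)+O(J))k^6$. Hence $U(z)\ge c$. ∎

### 6.3. The classical field

The next proof averages over small sources, as in [Bog72]. It bounds variances by susceptibilities, as in [PS91].

*Proof of Proposition 2.2.* The Fermi sea shows that $E(K)\le E_F+Ck^6$. Lemma 3.5 with $\zeta=0$, together with (3.3), gives
$$\langle K\rangle\ge E_F+c\mathcal E-Ck^6\mathsf L^{60}.\tag{6.1}$$

Let $\varrho_0\ge0$ be a mollifier at scale $1/q_0$, with Fourier support in $|q|\le q_0$. Put $\sigma=k^{-4\beta}$ and $\mathbf A_{x'}=O(\varrho_0(X-x')\phi^\sigma(r))$. Then $\|\mathbf A\|^2\lesssim\mathcal N$. Let $Y_1,\dots,Y_J$ be the real and imaginary parts of the non-zero operators $|\Lambda|^{-1/2}\int e^{-iqx}\mathbf A_x\,dx$. Their number is $J\lesssim q_0^3|\Lambda|$.

Let $\mathsf E(h)$ be the total ground state energy of $K_h=K+h\cdot Y$, for $|h|\le k^{9/2+\beta/4}|\Lambda|^{1/2}$. The source has size $O(k^{3+\beta/4}\mathcal E^{1/2})$ per volume. By (6.1), every ground state of $K_h$ therefore has $\mathcal E\lessapprox k^6$ and $\langle K\rangle\le E(K)+o(k^6)$.

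The function $\mathsf E$ is concave, and $|\nabla\mathsf E|\lessapprox k^{3/2}|\Lambda|^{1/2}$. By the divergence theorem on the ball, there is a point $h$ of twice differentiability with
$$-\Delta\mathsf E(h)\lessapprox Jk^{-3-\beta/4}.$$
Let $\Psi$ be a ground state there. Test $K_h+h'Y_i$ with the vectors $(1+\epsilon(Y_i-\langle\Psi,Y_i\Psi\rangle))\Psi$ and optimize in $\epsilon$. To second order in $h'$ this gives
$$(\operatorname{Var}Y_i)^2\le-\tfrac14\,\partial_i^2\mathsf E(h)\,\langle\Psi,[Y_i,[K_h,Y_i]]\Psi\rangle .$$

The term $\mathbb S$ contributes $O(k^{5/2})$ to the double commutator. The rest is a spatial average of operators supported in balls $B$ of radius $C\sigma$ and form bounded by $\sigma^C(1+N_B)^3$. Their vacuum expectation is $O(\sigma^{-3})$, since $\langle\phi^\sigma,(-2\Delta+V)\phi^\sigma\rangle=O(\sigma^{-3})$. By (3.2), their averaged expectation in $\Psi$ differs from it by $\lessapprox\sigma^Ck^{3/2}$. For small $\beta$ we conclude that
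$$|\Lambda|^{-1}\sum_i\operatorname{Var}Y_i\lessapprox q_0^3\,k^{-3/2-\beta/8}\sigma^{-3/2}\le k^{3+2\beta}.$$

By (3.2), $\|\mathbf A-\varrho_0*A\|\lessapprox\sigma^{-1}k^{3/2}+\sigma^Ck^3$. Also $\|A-\varrho_0*A\|\lessapprox k^3/q_0$. Hence the function $z_0=\varrho_0*\langle\Psi,A\Psi\rangle$ satisfies $\|A-z_0\|^2\le k^{3+\beta}$. By (3.3), $\operatorname{av}|z_0|^4\lesssim\mathcal E$.

Let $\pi_\tau$ be the projection of $\mathbb C^3$ onto the ball of radius $\tau$, and put $z_\tau=\varrho_0*\pi_\tau(z_0)$. Then $\|z_\tau\|\le\|A\|$, $\|\nabla z_\tau\|\le\|\nabla A\|$, and
$$\|A-z_\tau\|^2\lesssim k^{3+\beta}+\operatorname{av}(|z_0|-\tau)_+^2 .$$

We first remove the logarithms from the bound on $\mathcal E$. Apply Lemma 3.5 with $t=1$, $m=k^3\mathsf L^{30}$ and $\zeta=z_\tau$, where $\tau=k^{3/2}\mathsf L^{C}$ and $C$ is large. By Proposition 2.5, (2.3) and the lower bound on $\nu-2\mu$,
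$$E_{\rm BCS}(z_\tau)+(A,\Omega_0A)\ge E_F-Ck^3\|A\|^2-Ck^6 .$$
With (3.3) this gives $\mathcal E\lesssim k^6$.

Now $\int_0^\infty\tau\operatorname{av}(|z_0|-\tau)_+^2\,d\tau\lesssim\operatorname{av}|z_0|^4\lesssim k^6$. So some $\tau\in k^{3/2}[\mathsf L^{15},\mathsf L^{30}]$ satisfies
$$\tau^2\operatorname{av}(|z_0|-\tau)_+^2\lesssim k^6/\log\mathsf L.$$
Take $m=\tau^2\sqrt{\log\mathsf L}$ and $\zeta=m(m+\Omega)^{-1}z_\tau$. These are admissible, since $m(m+\Omega)^{-1}$ contracts every $L^p$. Moreover $m\|A-z_\tau\|^2=o(k^6)$. Evaluating (2.2) in $\Psi$ proves the proposition. ∎

### 6.4. Low-energy states

*Proof of Theorem 1.10.* (i) Apply Theorem 1.9 with $M\pm\epsilon k^3M'$, using $\Psi$ as a trial state. Letting $k\to0$ and then $\epsilon\to0$ gives $k^{-3}(A,M'A)\to\bar w\cdot M'w$ for every Hermitian $M'$. By (6.1), $\|\nabla A\|\lessapprox k^3$. This extends the result to $|y|\le k^{-b}$.

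(ii) Apply Propositions 2.2–2.4 to $K+s\mathbb S$. Since $s\mathbb S$ changes all energies by $O(|s|k^6)$, the argument for (2.4) shows that the resulting $\zeta$ satisfies
$$\|\nabla\zeta\|^2+\operatorname{av}(\mathcal F(\zeta)-\min\mathcal F)\lesssim|s|k^6.$$
As $k\to0$ and then $s\to0$, the function $k^{-3/2}\zeta$ thus approaches the circle $\{e^{i\alpha}w\}$ in measure.

Use the notation and the units of Appendix B, with $s\mathbb S$ included in $H_p$. For a non-real spectral parameter $k^{1/2}\omega$, with $\omega$ fixed, and $|\xi_p|\lesssim k^{1/2}$, the gradient bound gives
$$\|(H_p-H_p^0)(H_p^0-k^{1/2}\omega)^{-1}\mathbf e\|\lesssim|s|^{1/2}+o(1).$$
So the spectral measures of $k^{-1/2}H_p$ and $k^{-1/2}H_p^0$ in the vector $\mathbf e$ have the same limit. For $k^{-1/2}\xi_p\to x\neq0$ this limit has no atom at zero.

In a ground state of the quadratic Hamiltonian, the occupation of $p$ is the weight of the negative half-line for the first spinor. Hence the expectation of $k^{-6}\mathbb S$ in that state tends to the claimed value, which we call $S_*$.

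By the variational principle, $E_{\rm BCS}(\zeta)$ is at least its value at $s=0$ plus $k^6(sS_*+o(s))$. Consequently
$$\langle K+s\mathbb S\rangle\ge E(K+s\mathbb S)\ge E(K)+k^6(sS_*+o(s))-o(k^6).$$
Taking both signs of $s$ concludes the proof. ∎

## Appendix A. Stability

We work on $\mathbb R^3$ and assume only that $V$ is resonant. Let $T$ and $\mathcal V$ be the kinetic energy and the pair interaction. We shall prove that, for suitable constants,
$$\langle T+\mathcal V\rangle+C\mathcal N_3(D_0)\ge c\mathcal P.\tag{A.1}$$

*Proof of Propositions 1.3 and 3.2, given (A.1).* Proposition 1.3 follows from (A.1) and (3.2). For a stable interaction, $\langle H^0\rangle$ controls both $\mathcal N_3(D_0)$ and the term with $W$. Hence $\langle H^0\rangle\ge c\mathcal P$. Cutting off $\phi$ at $1/\kappa$ increases $\mathcal P$ to at most $C\mathcal P+C\kappa^3\|A\|^2$.

Now map the torus isometrically to $\mathbb R^3$, by multiplying with a window $h$ satisfying $\sum_jh(\cdot+jL)^2=1$ and varying only in a layer of width one. Apart from $T$, all terms have finite range and are locally bounded by the cube of the particle number. After averaging over translations, the layer contributes $O_\kappa(L^{-1}(\mathcal N+\mathcal N_3(4)))$ per volume. ∎

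We need two commutator estimates of Calderón type. For $S\ge1$ let $\varrho_S=S^{-3}\varrho(\cdot/S)$ and $\bar a=\varrho_S*a$.

**Lemma A.1.** *Let $|\nabla^j\hat D(p)|\lesssim|p|^{-j}$ for all $j$, and put $\delta A=A_y-A_x$. For all components, and with $\bar a^\#$ either $\bar a$ or $\bar a^*$,*
$$\Big\|\int D(x-y)\,\bar a_y^\#\,\delta A\,dy\Big\|\lesssim S^{-1/2}\|\nabla A\|,$$
$$\Big|\iint D(x-y)\langle\bar a_y\delta A\Psi,\bar a_x\delta A\Psi\rangle\Big|\lesssim S^{-1}\|\nabla A\|^2.$$

*Proof.* Decompose $\bar a=\sum_Ra^R$ dyadically, with momenta $|p|\sim1/R$. The numbers $n_R=\|a^R_x\|_{\rm op}$ satisfy $\sum_RRn_R\lesssim S^{-1/2}$. For given $R$ write $D=D'+D''$, where $D''$ contains the momenta below $1/(10R)$. Then $|D'(x)|\lesssim|x|^{-3}\langle x/R\rangle^{-10}$.

In the first estimate, $D'$ contributes $CRn_R\|\nabla A\|$. Further, $D''*a^R=0$, and $D''*(a^RA)$ only involves momenta of $A$ above $c/R$. So $D''$ contributes the same amount.

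In the second estimate consider pieces $a_y^R$ and $a_x^{R'}$ with $R'\le R$, say. We claim the bound $CRn_RR'n_{R'}\|\nabla A\|^2$. For $D'$ this is clear if $R'\sim R$. Otherwise momentum conservation at fixed $x-y$ restricts one factor $\delta A$ to momenta above $c/R'$. That factor has norm $O(R'\|\nabla A\|)$, and the other has norm at most $|x-y|\|\nabla A\|$.

For $D''$ expand both factors $\delta A$. The two terms with both $A$'s at the same point vanish. The term $\langle a_y^RA_y\Psi,a_x^{R'}A_x\Psi\rangle$ is bounded as in the first estimate. So is the last term, after anticommuting $a_y^{R*}$ and $a_x^{R'}$. The anticommutator vanishes unless $R'\sim R$. Its product with $D''$ is a multiplier of size $O(n_Rn_{R'})$ supported at momenta $\sim1/R$, which gives the same bound. ∎

*Proof of (A.1).* Let $\mathcal P_0=\|\nabla\tilde a\|^2+\|\nabla A\|^2$. Since $\phi$ is harmonic outside the unit ball, $\phi'=\phi-\varrho_S*\phi$ is supported in $B(0,2S)$. Lemma A.1, with $D=\nabla\phi$ and $S=1$, gives $\|a(\nabla\phi_x)A_x\|^2\lesssim\|\nabla A\|^2+\mathcal N_3(C)$. It therefore suffices to bound $\mathcal P_0$.

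*Step 1: completing the square.* We claim that
$$\langle T\rangle=\|\nabla\tilde a\|^2+\langle\mathcal V_S\rangle+O(S^{-1/2}\mathcal P_0)+O_S(\mathcal N_3(CS)),\tag{A.2}$$
where $\mathcal V_S$ is the second quantization of a bounded two-body operator of finite range. Put
$$Y_x=\nabla\big[a^*(\phi'_x)\cdot A_x+(\phi*(\bar a^*A))_x\big].$$
By Lemma A.1 and $\|\varrho_S*\phi\|_2\lesssim S^{-1/2}$, we have $\|\nabla a-Y-\nabla\tilde a\|\lesssim S^{-1/2}\|\nabla A\|$. Write
$$\langle T\rangle=\|\nabla a-Y\|^2+2\operatorname{Re}(\nabla a,Y)-\|Y\|^2 .$$
Integrate by parts, using that $\Delta\phi$ has compact support, and normal order. The last two terms then consist of finite-range two-body terms, finite-range three-body terms, and the exchange term
$$\sum_{i,j}\iint D_{ij}(x-y)\langle\bar a_yA_{x,i}\Psi,\bar a_xA_{y,j}\Psi\rangle,\qquad\hat D_{ij}=p^2\overline{\hat\phi_i}\hat\phi_j .$$
In it substitute $A_x=A_y-\delta A$ on the left and $A_y=A_x+\delta A$ on the right. By Lemma A.1 it is $O(\|\bar aA\|^2+S^{-1}\|\nabla A\|^2)$. This proves (A.2).

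*Step 2: two particles.* Let $\psi(x,y)$, $\alpha(x)$ and $\tilde\psi=\psi-\phi(r)\cdot\alpha(x)$ be the vacuum components of $a_ya_x\Psi$, $A_x\Psi$ and $a_y\tilde a_x\Psi$. Write $\psi=\phi(r)\cdot\alpha_0(X)+\psi'$ with $\int l\psi'\,dr=0$, so that $\alpha=\varrho*\alpha_0$.

The form $V$ is compact on $\dot H^1$, and the odd kernel of $-2\Delta+V$ is spanned by $\phi$. Hence
$$\langle T+\mathcal V\rangle\gtrsim\|\nabla_r\psi'\|^2+\|\nabla_X\psi\|^2\gtrsim\mathcal P_0,$$
where we used $\phi,\langle r\rangle\nabla\phi\in L^2$. By (A.2) there is a $c>0$ such that, for all large $S$,
$$(1-3c)\|\nabla_x\tilde\psi\|^2+\langle\mathcal V_S+\mathcal V\rangle\ge3c\|\nabla\alpha\|^2 .$$

We localize this inequality. Let $\theta(r)$ be radial, equal to $1$ for $|r|\le R$ and to $0$ for $|r|\ge D$, with $|\nabla\theta|\le\delta/|r|$. Apply the inequality to $\theta\psi+(1-\theta)\phi\cdot\alpha(X)$. For $R\gg S$ this changes neither $\alpha$ nor $\langle\mathcal V_S+\mathcal V\rangle$. The function $\nabla_x\tilde\psi$ becomes
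$$\theta\nabla_x\tilde\psi+(\psi-\phi\cdot\alpha(X))\nabla\theta+(1-\theta)\nabla_x\big[\phi\cdot(\alpha(X)-\alpha(x))\big].$$
The last term has norm $O(R^{-1/2}\|\nabla\alpha\|)$. The function $\psi-\phi\cdot\alpha(X)$ is odd in $r$. By Poincaré's inequality on spheres, the middle term has norm $O(\delta)(\|\nabla_x\tilde\psi\|_{D}+\|\nabla\alpha\|)$. So for some $D=D(S)$,
$$(1-2c)\|\nabla_x\tilde\psi\|_D^2+\langle\mathcal V_S+\mathcal V\rangle\ge2c\|\nabla\alpha\|^2.\tag{A.3}$$

*Step 3: many particles.* For each configuration $Z$, apply (A.3) to $\psi=\theta_Z(X)(a_ya_x\Psi)(Z)$. Here $\theta_Z$ is Lipschitz, vanishes within distance $3D$ of $Z$, and equals $1$ beyond distance $4D$. Integrate over $Z$.

Removing $\theta_Z$ from $\alpha$ and from $\mathcal V_S+\mathcal V$ costs $O_D(\mathcal N_3(CD))$. The same holds for the terms with $\nabla\theta_Z$, and for the last term of $a_y\tilde a_x=G_{xy}+a^*(\phi_x)a_yA_x$. Finally,
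$$\int dZ\iint_{|x-y|\le D}\theta_Z^2\,|(a_y\nabla\tilde a_x\Psi)(Z)|^2\le\|\nabla\tilde a\|^2,$$
because $y$ is then the only particle within distance $D$ of $x$.

Together with (A.2) we obtain
$$\langle T+\mathcal V\rangle\ge(c-CS^{-1/2})\mathcal P_0-C_S\mathcal N_3(CD).$$
Choose $S$ large. ∎

## Appendix B. The BCS Energy of a Varying Field

We reduce Proposition 2.5 to one-dimensional Dirac operators, as in Andreev's approximation [And64]. These are treated by a Thouless-type formula, in the Riccati variables of [SM95]. The resulting inequality is analogous to a bound of Guerra, Rosen and Simon on vacuum energies [GRS72].

*Proof of Proposition 2.5.* For constant $\zeta$ the Hamiltonian is diagonalized explicitly. In general, rescale lengths so that the Fermi momentum is $1$, and put $\epsilon=k^{1/2-\beta}$. The pairing operator $\Delta$, with kernel $\zeta(X)\cdot v(r)$, then has norm $O(\epsilon)$ and shifts momenta by at most $\epsilon$. It suffices to prove the bound with an error $O(\epsilon^{2.1})=o(k)$.

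On the modes $|p|\le10$,
$$|\Lambda|E_{\rm BCS}=\tfrac12\operatorname{Tr}\xi-\tfrac14\operatorname{Tr}|H|,\qquad H=\begin{pmatrix}\xi&\Delta\\\Delta^*&-\xi\end{pmatrix}.$$
With $\mathbf e$ running over the two normalized constant spinors, define
$$\tau(B)=\sum_{\mathbf e}\langle\mathbf e,|B|\mathbf e\rangle=\frac2\pi\int_0^\infty\sum_{\mathbf e}\big(1-\omega\operatorname{Im}\langle\mathbf e,(B-i\omega)^{-1}\mathbf e\rangle\big)\,d\omega.\tag{B.1}$$
Then $\operatorname{Tr}|H|=\sum_p\tau(H_p)$, where $H_p=e^{-ipx}He^{ipx}$.

Let $\boldsymbol\Delta_p(x)$ be the off-diagonal Hermitian matrix with entry $\zeta(x)\cdot\hat v(p)$. With $\theta=p/|p|$, put
$$H_p^0=\xi_p\sigma_3+\boldsymbol\Delta_p,\qquad H^0_{\xi,\theta}=\xi\sigma_3+\boldsymbol\Delta_\theta,\qquad H^1_{\xi,\theta}=(\xi-2i\theta\cdot\nabla)\sigma_3+\boldsymbol\Delta_\theta .$$
We must bound $|\Lambda|^{-1}\sum_p(\tau(H_p)-\tau(H_p^0))$ from above.

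*Step 1: away from the Fermi surface.* Let $|\xi|\ge\epsilon^{0.9}$. Expand the resolvents in the off-diagonal part to third order. Odd orders vanish. The second-order terms for $H_p$ and $H_p^0$ differ only by momentum shifts of size $\epsilon$. Including the remainder, the integrands in (B.1) differ by $O(\epsilon^3(|\xi|+\omega)^{-3})$. The same holds for $H^1_{\xi,\theta}$ and $H^0_{\xi,\theta}$. In both cases this region contributes $O(\epsilon^{2.1})$.

*Step 2: near the Fermi surface.* Let $|\xi_p|\le\epsilon^{0.9}$. In (B.1), the range $\omega\le\epsilon^{1.2}$ contributes $O(\epsilon^{1.2})$, and the range $\omega\ge1$ contributes $O(\epsilon^{1.8})$.

In between, $u=(H^1_{\xi_p,\theta}-i\omega)^{-1}\mathbf e$ satisfies $\|\nabla^ju\|\lesssim\omega^{-1}\epsilon^{0.8j}$ for $j\le2$, since $|\nabla^j\boldsymbol\Delta|\lesssim\epsilon^{1+j}$. Hence $\|(H_p-H^1_{\xi_p,\theta})u\|\lesssim\omega^{-1}\epsilon^{1.6}$. The resolvent identity gives
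$$\tau(H_p)=\tau(H^1_{\xi_p,\theta})+O(\epsilon^{1.2}).$$
Similarly $\tau(H_p^0)=\tau(H^0_{\xi_p,\theta})+O(\epsilon^{1.2})$. These estimates persist if $p$ is moved by $O(1/L)$ on one side. So the sum may be replaced by an integral, with $dp=\frac12(1+O(\epsilon^{0.9}))\,d\xi\,d\theta$. It remains to show that, for each $\theta$,
$$\int_{\mathbb R}\big(\tau(H^1_{\xi,\theta})-\tau(H^0_{\xi,\theta})\big)\,d\xi\le0.\tag{B.2}$$

*Step 3: one dimension.* On a line $x+2t\theta$, and after exchanging the two components, the equation $(H^1_{0,\theta}-i\omega)u=0$ reads
$$u'=\begin{pmatrix}\omega&D\\\bar D&-\omega\end{pmatrix}u,\qquad|D|=|\zeta\cdot\hat v(\theta)|.$$
We have $(|u_1|^2-|u_2|^2)'=2\omega|u|^2$. Thus there are a growing solution proportional to $(1,\alpha_+)$ and a decaying solution proportional to $(\alpha_-,1)$. The $\alpha_\pm$ are uniquely determined functions on the torus with $|\alpha_\pm|<1$, and
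$$\alpha_+'=\bar D-2\omega\alpha_+-D\alpha_+^2,\qquad\alpha_-'=D+2\omega\alpha_--\bar D\alpha_-^2 .$$

The mean growth rate is $\Gamma(\omega)=\operatorname{av}\operatorname{Re}(\omega+D\alpha_+)$. It cannot exceed the mean norm of the matrix above, so
$$\Gamma(\omega)\le\Gamma_0(\omega):=\operatorname{av}\sqrt{\omega^2+|D|^2}.$$
Also $\Gamma-\Gamma_0=O(\omega^{-2})$ for large $\omega$, since $\alpha_+=\bar D/(2\omega)+O(\omega^{-2})$.

Let $Q=\alpha_-/(1-\alpha_+\alpha_-)$. The Riccati equations give $(Q\,\partial_\omega\alpha_+)'=D\,\partial_\omega\alpha_+-2\alpha_+Q$. Averaging, we find
$$\partial_\omega\Gamma=\operatorname{av}\operatorname{Re}\frac{1+\alpha_+\alpha_-}{1-\alpha_+\alpha_-}.$$
The Green function built from the two solutions has trace $i(1+\alpha_+\alpha_-)/(1-\alpha_+\alpha_-)$ on the diagonal. By Fourier inversion along the line,
$$\int\sum_{\mathbf e}\operatorname{Im}\langle\mathbf e,(H^1_{\xi,\theta}-i\omega)^{-1}\mathbf e\rangle\,d\xi=2\pi\,\partial_\omega\Gamma .$$
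The same formula holds for $H^0_{\xi,\theta}$ with $\Gamma_0$. Step 1 justifies exchanging the integrals over $\xi$ and $\omega$. The left side of (B.2) therefore equals
$$-4\int_0^\infty\omega\,\partial_\omega(\Gamma-\Gamma_0)\,d\omega=4\int_0^\infty(\Gamma-\Gamma_0)\,d\omega\le0.\qquad∎$$
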